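\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\ns}{\mathbin{\#}}
\newcommand{\FP}{\mathrm{FP}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}
\title[The Singer conjecture]{Hughes-free division rings and the Singer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
Let $M$ be a closed aspherical manifold of dimension $n$ with fundamental
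group $\Gamma$. The Singer conjecture (see \cite[Chapter 11]{Lu}) is the
assertion that the $L^2$-Betti numbers of $\Gamma$ satisfy
\begin{equation}\label{eq:singer}
b_j^{(2)}(\Gamma)=0\qquad\text{for } 2j\neq n.
\end{equation}
For even $n$ it implies the Hopf--Thurston inequality $(-1)^{n/2}\chi(M)\geq0$.
The action dimension conjecture of Davis and Okun \cite{DO} asks for more: if a
group acts properly on a contractible $n$-manifold, cocompactly or not, then its
$L^2$-Betti numbers should vanish in degrees above $n/2$.

A group $G$ is locally indicable if each of its nontrivial finitely generated
subgroups maps onto $\Z$. For such groups the $L^2$-Betti numbers are of a
purely algebraic nature. Given a field $k$, Hughes \cite{Hu1} singled out a
division ring of fractions $D$ of the group algebra $kG$, now called
Hughes-free, which is unique if it exists. By the work of Jaikin-Zapirain and
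L\'opez-\'Alvarez \cite{JL} it always exists in characteristic zero, and for
$k=\Q$ one has $b_j^{(2)}(G)=\dim_DH_j(G;D)$. Let $\Hc$ be the class of locally
indicable groups for which it exists for $k=\F_2$. This class contains all
bi-orderable groups, all iterated extensions of bi-orderable groups, and all
groups which are residually (amenable and locally indicable). Conjecturally it
contains every locally indicable group (see \cite{FGS}).

Apart from the classical cases, such as locally symmetric spaces and K\"ahler
hyperbolic manifolds, (\ref{eq:singer}) has recently been proved in dimension
four \cite{OA}, and in all dimensions under two hypotheses on $\Gamma$.
The paper \cite{SG} treats the groups which virtually embed in a right-angled
Artin group, and \cite[Corollary 9.8]{LR} extends this to the virtually
residually torsion-free nilpotent groups. All the groups in these last two
results are residually finite and virtually bi-orderable.

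In this article we prove the Singer conjecture whenever $\Gamma$ is virtually
bi-orderable, and more generally whenever $\Gamma$ has a subgroup of finite index
in $\Hc$. No residual property of $\Gamma$ is required. For such $\Gamma$ of type
$\FP_\infty$ we also prove the action dimension conjecture. It turns out that
Poincar\'e duality is not needed for the vanishing in low degrees. We show that
\[
H^j(\Gamma;\F_2\Gamma)=0\ \text{ for } j\leq 2m
\qquad\Longrightarrow\qquad
b_j^{(2)}(\Gamma)=0\ \text{ for } j\leq m,
\]
so that the $L^2$-Betti numbers of a duality group of this kind vanish below half
its dimension. These statements are collected in Theorem \ref{thm:main}. For an
arbitrary locally indicable group they remain conditional on the existence of
the Hughes-free division ring over $\F_2$.

The results rest on an algebraic fact which holds over every field. If $D$ is
any Hughes-free division ring of $kG$, then $D\otimes_kD$ is a \emph{flat}
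$kG$-module for the diagonal action (Theorem \ref{thm:flat}). This is so
although $D$ itself is not flat as soon as $G$ has a nonzero Betti number over $D$
in positive degree. In particular $\Tor_j^{kG}(D,D)=0$ for $j>0$, that is, $D$ is
stably flat in the sense of \cite{NR}. This last property is classical for
amenable groups and for free groups. In characteristic zero we obtain it,
unconditionally, for all locally indicable groups. We use it a second time to lift
$D$ from characteristic $p$ to characteristic zero, which allows us to compare
Betti numbers in the two characteristics without approximating $G$ by quotients.

The plan of passing from the tensor square of $D$ to $D$ itself by means of
Steenrod's cup-$i$ products is that of \cite{SG}, and we reproduce that argument
in the Appendix in the generality which we need. It is the only place where
characteristic two matters. For odd $p$ the mod $p$ analogue of
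(\ref{eq:singer}) is false \cite{AOS1}, \cite{AOS2}.

What is new here is the flatness theorem and its proof. A homomorphism from a
subgroup $H$ onto $\Z$ deforms a relation in $D\otimes_kD$ with coefficients
defined over $H$ into a rational one-parameter family of relations. Each Laurent
coefficient of this family at $t=0$ is again a relation, and these coefficients
determine the original relation at $t=1$. For a suitable choice of $H$ the
coefficients are strictly simpler than the relation we started with. To make this
precise we use a variant of the induction on the complexity of rational
expressions which was introduced by Hughes \cite{Hu1} and developed by Dicks,
Herbera and S\'anchez \cite{DHS}.

\section{Hughes-free division rings}
All groups in this paper are countable. Let $k$ be a field and let $G$ be a
locally indicable group. Tensor products without a subscript are taken over $k$.
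A division ring of fractions of $kG$ is a division ring $D\supset kG$ which is
generated by $kG$ as a division ring. Then $k$ is central in $D$. For a subgroup
$H\subset G$ we denote by $D_H$ the division subring generated by $kH$.
\begin{dfn}
We call $D$ Hughes-free if the following holds. For every finitely generated
subgroup $H\subset G$, every surjective homomorphism $\chi:H\to\Z$ with kernel
$N$, and every $\tau\in H$ with $\chi(\tau)=1$, the sum $\sum_{n\in\Z}D_N\tau^n$
is direct.
\end{dfn}
In this case $D_H$ is a Hughes-free division ring of $kH$ for every subgroup $H$.

\subsection{Basic properties}
We will use the following known results.
\begin{thm}\label{thm:known}
\begin{enumerate}
\item[(i)] (\cite{Hu1}, see also \cite{DHS}) Any two Hughes-free division rings of
$kG$ are isomorphic by an isomorphism which is the identity on $kG$.
\item[(ii)] (\cite{Gr}) Let $D$ be a Hughes-free division ring of $kG$. There is a
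left order on $G$ such that the left action of $kG$ on the space $k((G))$ of
formal sums with well-ordered support extends to an action of $D$.
\item[(iii)] (\cite{JL}) The division closure $D_\Q$ of $\Q G$ in the algebra
$\Uc(G)$ of operators affiliated with the von Neumann algebra of $G$ is a
Hughes-free division ring of $\Q G$.
\end{enumerate}
\end{thm}
Let $C$ be a chain complex of free left $\Z G$-modules. Its $L^2$-Betti numbers
can be computed with coefficients in $\Uc(G)$ (\cite[Chapter 8]{Lu}), and
$\Uc(G)$ is free over $D_\Q$. Hence
\begin{equation}\label{eq:betti}
b_j^{(2)}(C)=\dim_{D_\Q}H_j(D_\Q\otimes_{\Z G}C).
\end{equation}
The numbers $b_j^{(2)}(G)$ are obtained by taking for $C$ a free resolution of $\Z$.

From now on $D$ denotes a Hughes-free division ring of $kG$.
\begin{lem}\label{lem:basic}
\begin{enumerate}
\item[(i)] There is a $k$-linear anti-automorphism $a\mapsto a^*$ of $D$ with
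$g^*=g^{-1}$ for $g\in G$.
\item[(ii)] Let $H\subset G$ be a subgroup and let $R$ be a set of representatives
of the cosets $Hg$. Then the sum $\sum_{g\in R}D_Hg$ is direct.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The map $g\mapsto g^{-1}$ embeds $kG$ in $D^{op}$. This embedding is
Hughes-free because $D_N\tau^n=\tau^nD_N$. Now apply Theorem \ref{thm:known}(i).

(ii) The projection of $k((G))$ onto the series supported in $Hg$ commutes with
$kH$. The elements of $D$ which commute with it form a division subring, so it
commutes with $D_H$. Suppose that $\sum_g d_gg=0$ with $d_g\in D_H$, and apply
this element to $1\in k((G))$. The series $d_gg\cdot1$ is supported in $Hg$.
Hence each of these series is zero, and therefore $d_g=0$.
\end{proof}

\subsection{The class $\Hc$}\label{sub:class}
\begin{dfn}
We denote by $\Hc$ the class of locally indicable groups $G$ such that $\F_2G$
has a Hughes-free division ring.
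\end{dfn}
Consider the locally indicable groups all of whose crossed products with division
rings have Hughes-free division rings of fractions. The Malcev--Neumann
construction shows that bi-orderable groups are among them, and by \cite{Hu2}
they form a class which is closed under extensions. Thus $\Hc$ contains every
group which has a finite subnormal series with bi-orderable factors. By \cite{J}
it also contains every group which is residually (amenable and locally indicable).
Further members can be found in \cite{FGS}.

\subsection{Twisting by a homomorphism onto $\Z$}\label{sub:twist}
Let $H\subset G$ be finitely generated, let $\chi:H\to\Z$ be surjective with
kernel $N$, and let $\chi(\tau)=1$. Conjugation by $\tau$ preserves $D_N$. Hence
\[
B=\bigoplus_{n\in\Z}D_N\tau^n
\]
is a skew Laurent polynomial ring over a division ring. It is therefore a left and
right Ore domain. Since $kH\subset B\subset D_H$, its division ring of quotients is
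$D_H$.

Let $t$ be a central indeterminate. The map
$\sum d_n\tau^n\mapsto\sum d_n\tau^nt^n$ is an injective homomorphism from $B$ to
the division ring $D_H((t))$ of formal Laurent series. It thus extends to a
homomorphism of $k$-algebras
\begin{equation}
\theta:D_H\to D_H((t)).
\end{equation}
This homomorphism is the identity on $D_N$, and $\theta(h)=ht^{\chi(h)}$ for
$h\in H$. If $L$ is a $D_H$-bimodule then $L((t))$ is a $D_H((t))$-bimodule.
\begin{lem}\label{lem:spec}
Let $L$ be a $D_H$-bimodule, and let $a_i,b_i\in D_H$ and $x_i\in L$ be finitely
many elements. If $\sum_i\theta(a_i)x_i\theta(b_i)=0$ in $L((t))$, then
$\sum_ia_ix_ib_i=0$.
\end{lem}
\begin{proof}
By the Ore conditions there are nonzero $u,v\in B$ such that $ua_i\in B$ and
$b_iv\in B$ for all $i$. Multiplying by $\theta(u)$ on the left and by $\theta(v)$
on the right we obtain
\[
\sum_i\theta(ua_i)\,x_i\,\theta(b_iv)=0.
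\]
For $y\in B$ the series $\theta(y)$ is a Laurent polynomial whose value at $t=1$
is $y$. So this is an identity in $L[t,t^{-1}]$, and at $t=1$ it reads
$u(\sum_ia_ix_ib_i)v=0$. The elements $u$ and $v$ are invertible in $D_H$.
\end{proof}

\section{Rational expressions}
\subsection{The bimodules $F_H(W)$}
For a subgroup $H\subset G$ we put $T_H=D_H\otimes D_H$, with the right action of
$H$ given by
\begin{equation}
(a\otimes b)\cdot h=ah\otimes h^{-1}b.
\end{equation}
For a left $kG$-module $W$ we define
\[
F_H(W)=T_H\otimes_{kH}W,
\]
and we write $a[w]b$ for $(a\otimes b)\otimes w$. Left multiplication on $a$ and
right multiplication on $b$ make $F_H(W)$ a $D_H$-bimodule, in which
\begin{equation}\label{eq:rel}
h[w]h^{-1}=[hw]\qquad(h\in H,\ w\in W).
\end{equation}
There is an obvious map of $D_H$-bimodules $F_H(W)\to F_G(W)$, natural in $W$.
\begin{lem}\label{lem:inj}
The map $F_H(kG)\to F_G(kG)=D\otimes D$ is injective.
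\end{lem}
\begin{proof}
Let $R$ be as in Lemma \ref{lem:basic}(ii). Then $R$ is a basis of the left
$kH$-module $kG$, so that $F_H(kG)=\bigoplus_{g\in R}T_H\otimes g$. The element
$a[g]b$ is sent to $ag\otimes g^{-1}b$. Thus the summand indexed by $g$ is mapped
injectively into $D_Hg\otimes D$. These subspaces of $D\otimes D$ are independent
by Lemma \ref{lem:basic}(ii).
\end{proof}
Let $H$ and $\chi$ be as in Subsection \ref{sub:twist}. We define
\begin{equation}\label{eq:thetaF}
\theta:F_H(W)\to F_H(W)((t)),\qquad a[w]b\mapsto\theta(a)[w]\theta(b).
\end{equation}
This is well defined because the twists on the two sides cancel. Indeed,
\[
\theta(ah)[w]\theta(h^{-1}b)
=\theta(a)\,ht^{\chi(h)}[w]h^{-1}t^{-\chi(h)}\,\theta(b)
=\theta(a)[hw]\theta(b).
\]
No grading of $W$ is involved, and so (\ref{eq:thetaF}) is natural in $W$.

\subsection{Expressions and their values}
\begin{dfn}
We define monomials, expressions and their values $|\cdot|\in D$ by a simultaneous
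recursion.
\begin{enumerate}
\item[(i)] An expression is a finite, possibly empty, formal sum of monomials, in
which no terms are collected or cancelled. Its value is the sum of their values.
It is called normalized if one of its monomials has tail $1$.
\item[(ii)] A monomial is a symbol
\begin{equation}\label{eq:mono}
m=\lambda f_1^{-1}\cdots f_r^{-1}g
\end{equation}
where $r\geq0$, $\lambda\in k^\times$, $g\in G$, and the $f_i$ are previously
constructed normalized expressions with nonzero value. Its value is
$\lambda|f_1|^{-1}\cdots|f_r|^{-1}g$. We call $g$ the tail and the $f_i$ the
denominators of $m$.
\end{enumerate}
\end{dfn}
The denominators of an expression $e$ are those of its monomials. The
\emph{height} of $e$ is $0$ if there are no denominators, and otherwise it exceeds
the largest height of a denominator by one. The \emph{letters} of $e$ are the tails
of its monomials together with the letters of its denominators. They form a finite
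subset of $G$. We say that $e$ is \emph{defined over} a subgroup $H$ if all its
letters lie in $H$. Then $|e|\in D_H$.

Let $W$ be a left $kG$-module. A \emph{marked monomial} is a symbol
\[
\lambda f_1^{-1}\cdots f_s^{-1}[w]f_{s+1}^{-1}\cdots f_r^{-1}g
\qquad(0\leq s\leq r,\ w\in W)
\]
obtained by inserting a single mark $[w]$ in a monomial (\ref{eq:mono}). A
\emph{marked expression} is a finite formal sum of marked monomials. Denominators
are never marked. The above terminology applies to marked expressions by ignoring
the marks; in particular, a mark contributes no letters. A marked expression $z$
which is defined over $H$ has an evident value $|z|_H\in F_H(W)$, whose image in
$F_G(W)$ is $|z|_G$.

We need four operations on these symbols.
\begin{enumerate}
\item[(a)] The \emph{conjugate} ${}^he$ is obtained by replacing each letter $g$ by
$hgh^{-1}$ and each mark $[w]$ by $[hw]$. This preserves normalized expressions.
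By (\ref{eq:rel}) it conjugates the value by $h$.
\item[(b)] The \emph{translate} $eh$ is obtained by replacing the tail $g$ of each
monomial of $e$ by $gh$. This multiplies the value by $h$ on the right.
\item[(c)] Let $m=\lambda ug$ and $m'=\lambda'u'g'$ be monomials, at most one of
which is marked, where $u,u'$ stand for the strings between the scalar and the tail.
Their \emph{product} is $mm'=\lambda\lambda'\,u\,({}^gu')\,gg'$. Its value is the
product of the values.
\item[(d)] Let $e$ be unmarked with $|e|\neq0$, and choose the tail $g$ of one of
its monomials. Then $f={}^{g^{-1}}(eg^{-1})$ is normalized and $|f|=g^{-1}|e|$. We
call $f^{-1}g^{-1}$ an \emph{inverse monomial} of $e$. Its value is $|e|^{-1}$.
\end{enumerate}
When the data are defined over $H$ (and $h\in H$) the result is defined over $H$,
and the assertions about marked values hold in $F_H(W)$. By (c) and (d) the values
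of the unmarked expressions form a division ring containing $kG$, which must be
$D$. It follows from (c) that every element of $F_G(W)$ is the value of a marked
expression.

\subsection{Complexity}
We write $\alpha\ns\beta$ for the natural (Hessenberg) sum of ordinals. It is
commutative, associative, and strictly increasing in each argument. Moreover,
\begin{equation}\label{eq:ord}
\text{a finite natural sum of ordinals smaller than $\omega^\alpha$ is smaller
than $\omega^\alpha$.}
\end{equation}
\begin{dfn}
The weight of a monomial $m$ with denominators $f_1,\dots,f_r$, and the complexity
of an expression $e=m_1+\dots+m_l$, are the ordinals
\[
\mu(m)=\omega^{c(f_1)}\ns\cdots\ns\omega^{c(f_r)},\qquad
c(e)=\omega^{\mu(m_1)}\ns\cdots\ns\omega^{\mu(m_l)}.
\]
Marks are ignored, and an empty sum is $0$.
\end{dfn}
Conjugation and translation do not change the complexity. Hence
\begin{equation}\label{eq:prod}
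\mu(mm')=\mu(m)\ns\mu(m').
\end{equation}
An inverse monomial of $e$ has weight $\omega^{c(e)}$, and a monomial $m$ of $e$
satisfies $\mu(m)\leq\omega^{\mu(m)}\leq c(e)\leq\omega^{c(e)}$. Thus
\begin{equation}\label{eq:bound}
\mu(m)\leq\omega^{c(e)}\quad
\text{if $m$ is a monomial of $e$ or an inverse monomial of $e$.}
\end{equation}

\subsection{Laurent coefficients}
Let $H$, $\chi$, $N$ and $\theta$ be as in Subsection \ref{sub:twist}. In this
subsection the values of marked expressions are taken in $F_H(W)$. An expression
defined over $H$ is called \emph{homogeneous} if all its denominators are defined
over $N$ and $\chi$ is constant on the tails of its monomials. Notice that a
normalized expression is homogeneous if and only if it is defined over $N$.
\begin{prop}\label{prop:exp}
\begin{enumerate}
\item[(i)] Let $e$ be a marked or unmarked expression defined over $H$ which is not
homogeneous. Then $\theta(|e|)=\sum_n|e_n|t^n$, where the $e_n$ are expressions of
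the same kind, defined over $H$, with $c(e_n)<c(e)$.
\item[(ii)] Let $f$ be a normalized unmarked expression with $|f|\neq0$ which is
defined over $H$ but not over $N$. Then every coefficient of $\theta(|f|^{-1})$ is
a finite sum of values of monomials defined over $H$ of weight smaller than
$\omega^{c(f)}$.
\end{enumerate}
\end{prop}
\begin{proof}
We use induction on the height. It is enough to show that (i) for $f$ implies (ii)
for $f$, and that (ii) for the denominators of $e$ implies (i) for $e$.

Let $f$ be as in (ii). It is not homogeneous, so by (i) we can write
$\theta(|f|)=\sum_{n\geq s}|f_n|t^n$ with $|f_s|\neq0$ and $c(f_n)<c(f)$ for all
$n$. Then
\[
\theta(|f|^{-1})=t^{-s}\sum_{l\geq0}
\Bigl(-\sum_{n>s}|f_s|^{-1}|f_n|\,t^{n-s}\Bigr)^l\,|f_s|^{-1}.
\]
Each coefficient of this series is a finite sum of values of products of monomials,
up to sign. Every factor in such a product is a monomial of some $f_n$ or an inverse
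monomial of $f_s$. By (\ref{eq:bound}) the factors have weight smaller than
$\omega^{c(f)}$. By (\ref{eq:prod}) and (\ref{eq:ord}) so have the products. This
proves (ii).

Now let $e$ be as in (i), and let $m$ be a monomial of $e$ with scalar $\lambda$,
denominators $f_1,\dots,f_r$ and tail $g$. We have
\begin{equation}\label{eq:thetam}
\theta(|m|)=\lambda\,\theta(|f_1|^{-1})\cdots\theta(|f_r|^{-1})\,g\,t^{\chi(g)},
\end{equation}
with the mark, if there is one, inserted in its place. We choose an expression
$m_n$ defined over $H$ whose value is the coefficient of $t^n$ in
(\ref{eq:thetam}), as follows.

If all the $f_i$ are defined over $N$ then $\theta(|m|)=|m|t^{\chi(g)}$. We put
$m_n=m$ for $n=\chi(g)$, and we let $m_n$ be empty for the other $n$.

Otherwise we multiply out (\ref{eq:thetam}). A denominator $f_i$ which is defined
over $N$ contributes the monomial $f_i^{-1}$, of weight $\omega^{c(f_i)}$. By (ii)
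each of the other denominators contributes monomials of weight smaller than
$\omega^{c(f_i)}$, and there is at least one such denominator. The scalar, the mark
and the tail have weight $0$. By (\ref{eq:prod}) we obtain for $m_n$ a finite sum
of monomials of weight smaller than $\mu(m)$. Hence $c(m_n)<\omega^{\mu(m)}$ by
(\ref{eq:ord}).

In both cases $c(m_n)\leq\omega^{\mu(m)}$, and equality holds only if all
denominators of $m$ are defined over $N$ and $\chi(g)=n$. Let $e_n$ be the formal
sum of the $m_n$ over the monomials $m$ of $e$. Since $e$ is not homogeneous, for
each $n$ at least one of these inequalities is strict. Thus $c(e_n)<c(e)$.
\end{proof}

\section{The flatness theorem}
\begin{thm}\label{thm:flat}
Let $k$ be a field, let $G$ be a locally indicable group, and let $D$ be a
Hughes-free division ring of $kG$.
\begin{enumerate}
\item[(i)] The right $kG$-module $T_G$ is flat.
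\item[(ii)] The left $kG$-module $D\otimes D$, with the action
$g(a\otimes b)=ga\otimes gb$, is flat.
\end{enumerate}
\end{thm}
\begin{proof}
Turn the module in (ii) into a right module by means of $g\mapsto g^{-1}$. Then
$a\otimes b\mapsto a^*\otimes b$ is an isomorphism onto $T_G$. So it is enough to
prove (i).

Let $W\subset kG$ be a left ideal. For a subgroup $H$ we denote by
$\iota_H:F_H(W)\to F_H(kG)$ the map induced by the inclusion. We have to show that
$\iota_G$ is injective. We prove by transfinite induction on $c(z)$ that every
marked expression $z$ satisfies
\begin{equation}\label{eq:claim}
\iota_G(|z|_G)=0\quad\Longrightarrow\quad|z|_G=0.
\end{equation}
This is clear if $z$ is empty. Let $z$ be nonempty with $\iota_G(|z|_G)=0$.
Translation affects neither $c(z)$ nor the two conditions in (\ref{eq:claim}), so
we may assume that $z$ is normalized. Let $H$ be the subgroup generated by the
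letters of $z$. By Lemma \ref{lem:inj} we have
\begin{equation}\label{eq:overH}
\iota_H(|z|_H)=0.
\end{equation}
If $H$ is trivial then $D_H=k$ and $\iota_H$ is the inclusion $W\subset kG$. Hence
$|z|_H=0$, and so $|z|_G=0$.

Suppose that $H$ is not trivial. It is finitely generated, so there is a surjective
homomorphism $\chi:H\to\Z$. The letters of $z$ do not all lie in its kernel. As $z$
is normalized, it is therefore not homogeneous. By Proposition \ref{prop:exp}(i),
\[
\theta(|z|_H)=\sum_n|z_n|_H\,t^n
\]
with marked expressions $z_n$ such that $c(z_n)<c(z)$. The map (\ref{eq:thetaF}) is
natural in $W$, so (\ref{eq:overH}) gives $\iota_H(|z_n|_H)=0$ for every $n$. Hence
$\iota_G(|z_n|_G)=0$, and $|z_n|_G=0$ by the induction hypothesis.

Write $|z|_H=\sum_ia_i[w_i]b_i$ with $a_i,b_i\in D_H$, and consider the
$D_H$-bimodule $L=F_G(W)$. In $L((t))$ we have
\[
\sum_i\theta(a_i)[w_i]\theta(b_i)=\sum_n|z_n|_G\,t^n=0.
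\]
Lemma \ref{lem:spec} now shows that $|z|_G=0$.
\end{proof}
\begin{cor}\label{cor:ext}
Let $D$ be a Hughes-free division ring of $kG$.
\begin{enumerate}
\item[(i)] We have $D\otimes_{kG}D=D$, and $\Tor_j^{kG}(D,D)=0$ for $j>0$.
\item[(ii)] If $L,L'$ are left $D$-modules then $\Hom_{kG}(L,L')=\Hom_D(L,L')$, and
\[
H^j(G;\Hom_k(L,L'))=\Ext^j_{kG}(L,L')=0\qquad\text{for } j>0.
\]
\end{enumerate}
\end{cor}
\begin{proof}
(i) The elements $a\in D$ with $a\otimes1=1\otimes a$ in $D\otimes_{kG}D$ form a
division subring containing $kG$. This gives the first assertion. Let $P$ be a free
resolution of the trivial module $k$. Then $P\otimes D$, with the diagonal action,
is a free resolution of $D$. The map $a\otimes(x\otimes b)\mapsto a[x]b$ identifies
$D\otimes_{kG}(P\otimes D)$ with $T_G\otimes_{kG}P$, which is exact in positive
degrees by Theorem \ref{thm:flat}.

(ii) Let $P$ be a free resolution of $L$ over $kG$. Since $L$ is a direct sum of
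copies of $D$, it follows from (i) that $D\otimes_{kG}P$ is a resolution of $L$
over $D$. Now use $\Hom_{kG}(P,L')=\Hom_D(D\otimes_{kG}P,L')$ and the exactness of
$\Hom_D(-,L')$.
\end{proof}

\section{Lifting to characteristic zero}
In this section $p$ is a prime, $k=\F_p$, and $D$ is a Hughes-free division ring of
$\F_pG$. An abelian group $V$ will be called \emph{complete} if it has no
$p$-torsion and $V=\varprojlim V/p^nV$. Then $V/p^nV$ is a free $\Z/p^n$-module.
\begin{lem}\label{lem:lift}
\begin{enumerate}
\item[(i)] There is a complete $\Z G$-module $V$ such that $V/pV=D$ as a left
$G$-module.
\item[(ii)] Let $H\subset G$ be a subgroup. Every $H$-endomorphism of $D$ lifts to
an $H$-endomorphism of $V$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Put $V_1=D$. Suppose that the action of $G$ has been lifted to a free
$\Z/p^n$-module $V_n$. Let $V_{n+1}$ be a free $\Z/p^{n+1}$-module with reduction
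$V_n$, and lift the action of each element of $G$ to an automorphism of $V_{n+1}$.
The failure of these lifts to be multiplicative is a $2$-cocycle with values in
$\End_k(D)$. It is a coboundary by Corollary \ref{cor:ext}(ii), so the lifts can be
corrected to give an action. We take $V=\varprojlim V_n$.

(ii) Suppose that the endomorphism has been lifted equivariantly to $V/p^nV$.
Choose an additive lift $\psi$ to $V/p^{n+1}V$. Then $h\mapsto h\psi h^{-1}-\psi$
is a $1$-cocycle of $H$ with values in
$\Hom(V/pV,p^nV/p^{n+1}V)=\End_k(D)$. It is a coboundary by Corollary
\ref{cor:ext}(ii), applied to $H$ and the $D_H$-module $D$. Hence $\psi$ can be
chosen equivariant, and we pass to the limit.
\end{proof}
\begin{prop}\label{prop:O}
There exist a complete ring $\Oc$ containing $\Z G$, and an isomorphism
$\Oc/p\Oc\simeq D$ compatible with $\Z G\to\F_pG$, such that:
\begin{enumerate}
\item[(i)] $E=\Oc[1/p]$ is a division ring.
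\item[(ii)] The division subring $E_G\subset E$ generated by $\Q G$ is Hughes-free.
\end{enumerate}
\end{prop}
\begin{proof}
Let $V$ be as in Lemma \ref{lem:lift} and put $\Oc=\End_G(V)^{op}$, acting on $V$
from the right. This ring is complete since $V$ is. An endomorphism with image in
$pV$ belongs to $p\Oc$. Therefore Lemma \ref{lem:lift}(ii) and Corollary
\ref{cor:ext}(ii) give $\Oc/p\Oc=\End_G(D)^{op}=D$.

Let $v\in V$ be a lift of $1\in D$. The map $\Oc\to V$, $x\mapsto vx$, is bijective
modulo $p$. Both sides are complete, so it is bijective. The formula $rv=v\rho(r)$
defines a ring homomorphism $\rho:\Z G\to\Oc$. Its reduction modulo $p$ is the
inclusion $\F_pG\subset D$, so $\rho$ is injective. We identify $\Z G$ with its
image and $V$ with $\Oc$. Then $G$ acts on $V$ by left multiplication.

By completeness every element of $\Oc\setminus p\Oc$ is a unit, and every nonzero
element is a power of $p$ times a unit. This proves (i).

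For a subgroup $N\subset G$ let $E_N\subset E$ be the division subring generated
by $\Q N$. We claim that the reduction $\bar x$ of an element $x\in E_N\cap\Oc$
lies in $D_N$. Choose a projection $\pi:D\to D_N\subset D$ of left $D_N$-modules.
Lift it to an $N$-endomorphism $\tilde\pi$ of $\Oc$ by Lemma \ref{lem:lift}(ii),
and extend $\tilde\pi$ to $E$. The elements of $E$ whose left multiplication
commutes with $\tilde\pi$ form a division subring which contains $\Z N$, and hence
contains $x$. Reducing modulo $p$ we find
$\bar x=\bar x\,\pi(1)=\pi(\bar x)\in D_N$, as claimed.

Now let $H$, $N$ and $\tau$ be as in the definition of Hughes-freeness, and suppose
that $\sum_nx_n\tau^n=0$ is a nontrivial relation with $x_n\in E_N$. After
multiplication by a power of $p$, the $x_n$ lie in $\Oc$ but not all in $p\Oc$. By
the claim, reduction modulo $p$ yields a nontrivial relation between the $\tau^n$
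over $D_N$. This is impossible, proving (ii).
\end{proof}
\begin{cor}\label{cor:comp}
Let $C$ be a chain complex of free left $\Z G$-modules such that $C_j$ has finite
rank. Then
\[
b_j^{(2)}(C)\leq\dim_DH_j(D\otimes_{\Z G}C).
\]
In particular $b_j^{(2)}(G)\leq\dim_DH_j(G;D)$ if $G$ is of type $\FP_j$ over $\Z$.
\end{cor}
\begin{proof}
Over any division ring, the dimension of the homology in degree $j$ is the rank of
$C_j$ minus the ranks of $\partial_j$ and $\partial_{j+1}$. Each of the latter is
the largest size of an invertible finite square submatrix. A square matrix over
$\Z G$ which is invertible over $D$ is invertible over $\Oc$, by completeness. It
is then invertible over $E$, and hence over the division subring $E_G$. By
Proposition \ref{prop:O} and Theorem \ref{thm:known}(i),(iii) we have
$E_G\simeq D_\Q$ over $\Q G$. The result follows from (\ref{eq:betti}).
\end{proof}

\section{The vanishing theorem}
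In this section $k=\F_2$, and manifolds are topological manifolds. The finiteness
conditions $\FP_m$ are meant over $\Z$. We say that a group $G$ satisfies
Poincar\'e duality of dimension $n$ over $\F_2$ if
$H^j(G;V)\simeq H_{n-j}(G;V)$ for all $j$ and all $\F_2G$-modules $V$.

\subsection{Homology with coefficients in $D$}
If $C$ is a complex of free left $kG$-modules then
\begin{equation}\label{eq:dual}
H^j(\Hom_{kG}(C,D))=\Hom_D(H_j(D\otimes_{kG}C),D).
\end{equation}
So homology and cohomology with coefficients in $D$ vanish in the same degrees.
Left modules are used as coefficients for homology by means of $g\mapsto g^{-1}$.
By Lemma \ref{lem:basic}(i) the left module $D$ then becomes isomorphic to the
right module $D$, and $D\otimes D$ becomes isomorphic to $T_G$.
\begin{thm}\label{thm:mod2}
Let $G\in\Hc$, and let $D$ be the Hughes-free division ring of $\F_2G$.
\begin{enumerate}
\item[(i)] Let $G$ act freely and properly on an $n$-manifold $X$ without boundary,
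and suppose that $H_i(X;\F_2)=0$ for $i>d$. Then $H_j(X/G;D)=0$ for $2j>n+d$. If
$X/G$ is compact this also holds for $2j<n-d$.
\item[(ii)] If $G$ satisfies Poincar\'e duality of dimension $n$ over $\F_2$, then
$H_j(G;D)=0$ for $2j\neq n$.
\item[(iii)] If $G$ is of type $\FP_{2m+1}$ and $H^i(G;\F_2G)=0$ for $i\leq2m$,
then $H_j(G;D)=0$ for $j\leq m$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) Put $Y=X/G$. For every $\F_2G$-module $V$, Poincar\'e duality with local
coefficients \cite{Sp} gives $H^i_c(Y;V)\simeq H_{n-i}(Y;V)$. By Theorem
\ref{thm:flat} we obtain
\[
H^i_c(Y;D\otimes D)\simeq H_{n-i}\bigl(T_G\otimes_{kG}C_*(X;\F_2)\bigr)
\simeq T_G\otimes_{kG}H_{n-i}(X;\F_2).
\]
This is zero for $i<n-d$. By Proposition \ref{prop:steenrod} it follows that
$H^m_c(Y;D)=0$ whenever $2m<n-d$. Applying duality once more, with $m=n-j$, we get
the first assertion. If $Y$ is compact then $H^m_c=H^m$, and the second assertion
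follows from (\ref{eq:dual}).

(ii) By Theorem \ref{thm:flat} we have
$H^i(G;D\otimes D)\simeq H_{n-i}(G;D\otimes D)=0$ for $i<n$. Hence $H^m(G;D)=0$ for
$2m<n$ by Proposition \ref{prop:steenrod}. Now (\ref{eq:dual}) gives the result for
$2j<n$, and duality gives it for $2j>n$.

(iii) Let $P$ be a free resolution of $k$ over $kG$ which is finitely generated in
degrees at most $2m+1$. In these degrees
\[
\Hom_{kG}(P,D\otimes D)=\Hom_{kG}(P,kG)\otimes_{kG}(D\otimes D).
\]
By Theorem \ref{thm:flat}(ii) we conclude that
$H^i(G;D\otimes D)=H^i(G;kG)\otimes_{kG}(D\otimes D)=0$ for $i\leq2m$. It remains
to apply Proposition \ref{prop:steenrod} and (\ref{eq:dual}).
\end{proof}

\subsection{$L^2$-Betti numbers}
\begin{thm}\label{thm:main}
Let $\Gamma$ be a group which has a subgroup of finite index in $\Hc$, for instance
a virtually bi-orderable group.
\begin{enumerate}
\item[(i)] Suppose that $\Gamma$ is the fundamental group of a closed aspherical
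$n$-manifold or, more generally, that $\Gamma$ is of type $\FP_\infty$ and satisfies
Poincar\'e duality of dimension $n$ over $\F_2$. Then $b_j^{(2)}(\Gamma)=0$ for
$2j\neq n$.
\item[(ii)] Suppose that $\Gamma$ acts properly on a contractible, or merely
$\F_2$-acyclic, $n$-manifold. If $2j>n$ and $\Gamma$ is of type $\FP_j$, then
$b_j^{(2)}(\Gamma)=0$.
\item[(iii)] If $\Gamma$ is of type $\FP_{2m+1}$ and $H^i(\Gamma;\F_2\Gamma)=0$ for
$i\leq2m$, then $b_j^{(2)}(\Gamma)=0$ for $j\leq m$. In particular, if $\Gamma$ is
a duality group of dimension $n$ then $b_j^{(2)}(\Gamma)=0$ for $2j<n$.
\item[(iv)] Let $X$ be a regular covering of a closed $n$-manifold with deck group
$\Gamma$. If $H_i(X;\F_2)=0$ for $i>d$, then $b_j^{(2)}(X;\Gamma)=0$ for
$|2j-n|>d$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $G\in\Hc$ be a subgroup of finite index. Passing from $\Gamma$ to $G$
multiplies the $L^2$-Betti numbers by the index. All the hypotheses are inherited
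by $G$; for Poincar\'e duality and for the cohomology with coefficients in the group
ring this is Shapiro's lemma. So we may assume that $\Gamma=G$. By Corollary
\ref{cor:comp} it is enough to prove the corresponding vanishing with coefficients
in $D$. In case (iv) we use here that a closed manifold has the homotopy type of a
finite CW-complex.

Part (i) follows from Theorem \ref{thm:mod2}(ii), and part (iv) from Theorem
\ref{thm:mod2}(i).

In (ii) we may replace the manifold by its interior $X$. The action is free because
$G$ is torsion-free. Thus $C_*(X;\F_2)$ is a free resolution of $\F_2$, and
$H_j(G;D)=H_j(X/G;D)$. Now apply Theorem \ref{thm:mod2}(i) with $d=0$.

The first assertion of (iii) follows from Theorem \ref{thm:mod2}(iii). A duality
group of dimension $n$ is of type $\FP$, and $H^i(G;\Z G)$ is zero for $i\neq n$
and torsion-free for $i=n$ (see \cite[Section VIII.10]{Br}). Hence
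$H^i(G;\F_2G)=0$ for $i<n$, which gives the second assertion.
\end{proof}
\begin{cor}
Let $M$ be a closed aspherical manifold of dimension $2m$ whose fundamental group
has a subgroup of finite index in $\Hc$. Then
$(-1)^m\chi(M)=b_m^{(2)}(\pi_1M)\geq0$.
\end{cor}
\begin{proof}
The Euler characteristic is the alternating sum of the $L^2$-Betti numbers.
\end{proof}

\subsection{Final remarks}
\subsubsection{The ranges of vanishing}
Let $\Gamma$ be a product of $r$ fundamental groups of closed orientable surfaces
of genus at least $2$. It is bi-orderable, and $b_r^{(2)}(\Gamma)\neq0$. This shows
that the ranges of degrees in Theorem \ref{thm:main}(i)--(iii) cannot be enlarged.
The product of these surfaces with a sphere $S^d$ does the same for (iv).

\subsubsection{Examples which are not residually finite}
Let $A=\langle a,s\mid sa^2s^{-1}=a^3\rangle$ be the Baumslag--Solitar group, which
is not residually finite. The kernel of the natural map $A\to\Z[1/6]\rtimes\Z$ acts
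freely on the Bass--Serre tree, and so it is free. Let $K$ be a compact aspherical
PL manifold with boundary such that $\pi_1K=A$.

The reflection group trick (\cite[Chapter 11]{Da}) attaches to each flag
triangulation of $\partial K$ a right-angled Coxeter group $W$ and an aspherical
manifold $U$ with a proper cocompact action of $W$. The manifold $U$ is an infinite
boundary connected sum of copies of $K$, so $\pi_1U$ is a free product of copies of
$A$. The kernel of the folding map $\pi_1U\to A$ is free by the Kurosh subgroup
theorem. The commutator subgroup $W'$ has finite index in $W$ and embeds in a
right-angled Artin group, so it is bi-orderable. Hence the fundamental group of the
closed aspherical manifold $U/W'$ has a finite subnormal series with bi-orderable
factors. By Subsection \ref{sub:class} it lies in $\Hc$, and Theorem \ref{thm:main}
applies. On the other hand it contains $A$. It is therefore not residually finite,
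and in particular not virtually residually torsion-free nilpotent.

\section{Appendix: Steenrod's products}
The argument in this appendix is the one used in \cite{SG}. We state it so as to
include cohomology with compact supports.

Let $k=\F_2$, let $G$ be any group, and let $X$ be a space with a free action of
$G$. Let $\mathcal A$ be a nonempty family of invariant subspaces of $X$ which is
closed under finite intersections. For a left $kG$-module $V$ we denote by $C^j(V)$
the space of equivariant $V$-valued singular $j$-cochains on $X$ which vanish on
the simplices of some member of $\mathcal A$. Let $h^j(V)$ be the cohomology of
this complex. Since the action is free, $C^j(V)$ is an exact functor of $V$.

If $X=EG$ and $\mathcal A=\{\emptyset\}$ then $h^j(V)=H^j(G;V)$. If $X\to X/G$ is a
covering of manifolds and $\mathcal A$ consists of the preimages of the complements
of compact sets, then $h^j(V)=H^j_c(X/G;V)$.

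Write $C_*$ for the singular chain complex of $X$ over $\F_2$. Steenrod \cite{St}
constructed natural maps $\Delta_i:C_*\to C_*\otimes C_*$ of degree $i\geq0$, which
send a simplex to a sum of tensor products of its faces, such that
\begin{equation}\label{eq:cupi}
\partial\Delta_i+\Delta_i\partial=(1+\sigma)\Delta_{i-1},\qquad
\Delta_i(u)=u\otimes u\ \text{ for every $i$-simplex $u$}.
\end{equation}
Here $\Delta_{-1}=0$, and $\sigma$ denotes the interchange of the two factors of a
tensor square.
\begin{prop}\label{prop:steenrod}
If $h^j(V\otimes V)=0$ for $j\leq2m$, then $h^j(V)=0$ for $j\leq m$.
\end{prop}
\begin{proof}
By induction on $m$ we may assume that $h^j(V)=0$ for $j<m$. Let $S$ and $I$ be the
kernel and the image of $1+\sigma$ on $V\otimes V$. The map $v\mapsto v\otimes v+I$
from $V$ to $S/I$ is additive and equivariant. By choosing a basis of $V$ one sees
that it is bijective. So we have exact sequences of $kG$-modules
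\[
0\to S\to V\otimes V\to I\to0,\qquad 0\to I\to S\to V\to0.
\]
They yield exact sequences
\[
h^{j-1}(I)\to h^j(S)\to h^j(V\otimes V),\qquad h^{j-1}(V)\to h^j(I)\to h^j(S).
\]
By induction on $j$ these show that $h^j(S)=h^j(I)=0$ for $j\leq m$. It is
therefore enough to lift a given cocycle $x\in C^m(V)$ to a cocycle in $C^m(S)$.

We view $x\otimes x$ as a map $C_*\otimes C_*\to V\otimes V$ which is zero outside
bidegree $(m,m)$, and we put
\[
c_i=(x\otimes x)\circ\Delta_i\in C^{2m-i}(V\otimes V)\qquad(0\leq i\leq m).
\]
Since $x$ is a cocycle, (\ref{eq:cupi}) gives $\delta c_0=0$ and
$\delta c_i=(1+\sigma)c_{i-1}$. Put $b_{-1}=0$. Suppose that $i<m$ and that
$c_i+(1+\sigma)b_{i-1}$ is a cocycle. By hypothesis it is equal to $\delta b_i$ for
some $b_i\in C^{2m-i-1}(V\otimes V)$. As $(1+\sigma)^2=0$, we get
\[
\delta\bigl(c_{i+1}+(1+\sigma)b_i\bigr)=(1+\sigma)c_i+(1+\sigma)c_i=0.
\]
In this way we arrive at a cocycle $y=c_m+(1+\sigma)b_{m-1}$ of degree $m$. By
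(\ref{eq:cupi}) its value on an $m$-simplex $u$ lies in $x(u)\otimes x(u)+I$. Hence
$y$ takes values in $S$ and is a lift of $x$.
\end{proof}

\end{document}
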